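\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}{\mathbb E}
\newcommand{\cn}{\mathcal N}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\title{Oscillatory Loomis--Whitney for Arbitrary Analytic Phases and Decay Beyond the Cauchy--Schwarz Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the oscillatory Loomis--Whitney form for every real analytic phase on $\R^d$, $d\ge3$, and all Lebesgue exponents for which decay is possible. We find the sharp decay exponent whenever it lies below an explicit threshold, and otherwise prove decay at the threshold. For bounded functions the threshold is strictly larger than the exponent $2^{1-d}$ given by repeated Cauchy--Schwarz. This gain comes from local singular value decompositions and the two-ends Furstenberg inequality.
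\end{abstract}

\section{Introduction}

This paper concerns the decay in $\lambda$ of
\begin{equation*}
\Lambda_d(f_1,\dots,f_d)=\int_U e^{i\lambda S(x)}\psi(x)\prod_{j=1}^d f_j(\pi_jx)\,dx,\qquad d\ge3.
\end{equation*}
Here $S$ is real analytic near the origin, $U$ is a small closed cube centered there, $\psi$ is smooth on $U$ (possibly of compact support), and $\pi_j$ deletes the $j$th coordinate. Put $D_d=\partial_1\cdots\partial_d$. We assume $D_dS\not\equiv0$, since otherwise the phase can be absorbed into the $f_j$.

Christ--Li--Tao--Thiele \cite{CLTT} proved power decay for polynomial phases. Gilula--O'Neill--Xiao \cite[Theorem 1.1]{GOX} obtained an explicit rate for phases that are nondegenerate with respect to their Newton polyhedron. They assume that $(p_1,\dots,p_d)$ dominates one of the tuples
\begin{equation}\label{eq:old}
(2^{d-1},2^{d-1},2^{d-2},\dots,2),\qquad (p(d),\dots,p(d)),\quad p(d)=\frac{d-1}{1-2^{1-d}}.
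\end{equation}
In terms of a Newton distance $\delta$, their rate is $\lambda^{-1/\delta}\log^d\lambda$ if $\delta\ge2^{d-1}$, and $\lambda^{-2^{1-d}}$ otherwise. They left open whether $2^{1-d}$ can be improved for bounded functions.

We remove the nondegeneracy hypothesis, treat the full range of exponents, and improve $2^{1-d}$. Write
\[
u_j=1/p_j,\qquad u(A)=\sum_{j\in A}u_j,\qquad P=\sum_{j=1}^du_j,\qquad v_j=1-P+u_j.
\]
Decay is impossible unless every $v_j>0$ (Section \ref{sec:sharp}). With $A$ ranging over the nonempty proper subsets of $\{1,\dots,d\}$, define $\vartheta$ and the threshold $\gamma$ by
\begin{equation}\label{eq:gamma}
\vartheta=\max_A\frac{u(A)}{1-2^{-|A|}},\qquad
\frac{2^{d-1}}{\gamma}=\begin{cases}1+(1-\vartheta)/400&\text{if }\vartheta\le1,\\ \min_A2^{|A|}(1-u(A))&\text{if }\vartheta\ge1.\end{cases}
\end{equation}

For degenerate phases the Newton distance must be replaced. A \emph{$\lambda$-Knapp family} is a collection of $n\ge1$ axis-parallel boxes $R\subset U$, with common side lengths $\ell=(\ell_1,\dots,\ell_d)$, such that $\lambda|R|\sup_R|D_dS|\le1$ and, for each $j$, the projections $\pi_jR$ are pairwise disjoint. Taking the supremum over these families, set
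\[
K(\lambda)=\sup n^{1-P}\ell^v,\qquad 1/\delta_*=\sup\{s:K(\lambda)=O(\lambda^{-s})\text{ as }\lambda\to\infty\}.
\]

\begin{theorem}\label{thm:main}
Let $S$ be real analytic with $D_dS\not\equiv0$, let $U$ be small enough, and let $p_j\in[1,\infty]$ satisfy $v_j>0$ for all $j$. For $\epsilon>0$ and $\lambda\ge2$,
\begin{equation*}
|\Lambda_d(f_1,\dots,f_d)|\lesssim\lambda^{\epsilon}\prod_{j=1}^d\|f_j\|_{p_j}
\begin{cases}\lambda^{-1/\delta_*}&\text{if }\delta_*\ge\gamma,\\ \lambda^{-1/\gamma}&\text{if }\delta_*<\gamma.\end{cases}
\end{equation*}
If $\psi$ has no zeros on $U$, no decay exponent larger than $1/\delta_*$ is possible. Moreover:
\begin{itemize}
\item[(i)] If $P\ge1$, then $\delta_*=\delta$, and $\lambda^\epsilon$ can be replaced by $\log^{2d+2}\lambda$.
\item[(ii)] If every $p_j=\infty$, then $\gamma=\frac{400}{401}2^{d-1}$, and $1/\delta_*$ is the supremum of those $s\le1/d$ for which $w^{-s}\in L^1(U)$, where
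\[
w=|D_dS|\prod_{j=1}^d\frac{|D_dS|}{|D_dS|+|\partial_jD_dS|}.
\]
\item[(iii)] If $S$ is nondegenerate, the estimate holds with $\delta$ in place of $\delta_*$, and with $\lambda^\epsilon$ replaced by $\log^d\lambda$ in the first case and by $1$ in the second.
\end{itemize}
\end{theorem}

Both tuples \eqref{eq:old} have $\vartheta=1$, so (iii) contains the theorem of \cite{GOX}. At those tuples, and for all exponents with $\vartheta\ge1$ when $d=3$, only the case $\delta_*\ge\gamma$ occurs. There the theorem gives the sharp exponent for every analytic phase. The condition $P\ge1$ in (i) cannot be relaxed. Part (i) is an analogue of the theorem of Phong--Stein--Sturm \cite{PSS} for functions of one variable, a possibility raised in \cite{GOX}.

The improvement of the threshold rests on the following estimate.

\begin{theorem}\label{thm:three}
Let $S$ be real and smooth on $[0,1]^3$, with $D_3S\neq0$ everywhere. For $\lambda\ge1$,
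\[
\Big|\int_{[0,1]^3}e^{i\lambda S}f(y,z)g(x,z)h(x,y)\,dx\,dy\,dz\Big|\le C\lambda^{-\frac14-\frac1{1600}}\|f\|_\infty\|g\|_\infty\|h\|_\infty.
\]
The constant depends only on a lower bound for $|D_3S|$ and on upper bounds for $D_3S$ and finitely many of its derivatives.
\end{theorem}

We do not claim that the second case of Theorem \ref{thm:main} is sharp. In particular, for $S=xyz$ and bounded functions, we only place the optimal exponent between $\frac14+\frac1{1600}$ and $\frac13$.

The exponent $1/4$ is tied to the Erd\H{o}s box problem \cite{CCW,KKM}, where it has recently been shown to be optimal \cite{Me}. To pass it we use the two-ends Furstenberg inequality of Wang--Wu \cite{WW}, as extended to curves by O'Regan--Wu--Yi \cite{OWY}. These results build on \cite{OS,RW,OPY}. The use of this inequality to obtain $L^p$ bounds beyond a sharp $L^2$ estimate is modeled on \cite{WW} and on Wu's work on the extension operator \cite{Wu}.

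\begin{corollary}
Let $\delta_*$ and $\gamma$ be as in Theorem \ref{thm:main}(ii), and let $0<s<1/\max(\delta_*,\gamma)$. Uniformly in $\eta>0$ and in real measurable $g_j$,
\[
\Big|\Big\{x\in U:\Big|S(x)-\sum_jg_j(\pi_jx)\Big|<\eta\Big\}\Big|\lesssim\eta^s.
\]
\end{corollary}

As in \cite{CLTT}, this follows by majorizing $\mathbf 1_{[-\eta,\eta]}$ with a dilated Schwartz function and applying Fourier inversion.

Section \ref{sec:back} gives the lower bounds and some facts about analytic functions. Section \ref{sec:three} proves Theorem \ref{thm:three}, and Section \ref{sec:higher} deduces local estimates for all dimensions and exponents. Section \ref{sec:proof} partitions $U$ into boxes on which these estimates apply.

\subsection{Notation and conventions}
\begin{itemize}
\item $\av$ denotes an average, $\ell^v=\prod\ell_j^{v_j}$, and $\|F\|_R=\sup_R|F|$. Dyadic intervals are half-open.
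\item $X\lessapprox Y$ means $X\le C_\epsilon\lambda^\epsilon Y$ for every $\epsilon>0$.
\item For an operator $T$, we write $\|T\|$, $\|T\|_{\HS}$ and $T^+$ for the operator norm, the Hilbert--Schmidt norm and the Moore--Penrose inverse.
\item A smooth amplitude can be expanded in a Fourier series and absorbed into the $f_j$. This applies to $\psi$, and to $1/\psi$ when $\psi$ has no zeros. We therefore take $\psi=1$.
\end{itemize}

\section{Background}\label{sec:back}

\subsection{Newton polyhedra and model phases}
Write $S=\sum c_\alpha x^\alpha$, discarding the monomials that omit a variable. The Newton polyhedron $\cn(S)$ is the convex hull of the sets $\alpha+[0,\infty)^d$ with $c_\alpha\ne0$, and $\delta$ is defined by $\delta v\in\partial\cn(S)$. Following \cite{GOX}, $S$ is \emph{nondegenerate} if, for every compact face $F$, the polynomial $D_d\sum_{\alpha\in F}c_\alpha x^\alpha$ has no zeros off the coordinate hyperplanes.

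For any point $a$, the fundamental theorem of calculus gives
\begin{equation}\label{eq:ftc}
S(x)=\int_{a_1}^{x_1}\!\!\cdots\int_{a_d}^{x_d}D_dS+\sum_jg_j(\pi_jx)
\end{equation}
for suitable real $g_j$. A \emph{model phase} is a smooth real function on $[0,1]^d$ such that $|D_dS|\sim1$ and the derivatives of $D_dS$ up to a large fixed order are $O(1)$. By extending $\log|D_dS|$ and using \eqref{eq:ftc}, we may assume that this holds on any fixed larger cube, and that the derivatives of $S$ itself are $O(1)$.

For model phases we use the known estimate
\begin{equation}\label{eq:diag}
\Big|\int_{[0,1]^d}e^{i\lambda S}\prod_jf_j\circ\pi_j\Big|\lesssim(1+|\lambda|)^{-2^{1-d}}\prod_j\|f_j\|_{p(d)}.
\end{equation}
For $d=2$ this is H\"ormander's $L^2$ inequality \cite{Ho}. For $d\ge3$ it is \cite[Theorem 4.2]{GOX}, together with the Loomis--Whitney inequality for small $\lambda$.

\subsection{Intuition: the exponent \texorpdfstring{$1/4$}{1/4}}
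The analogue of Theorem \ref{thm:three} fails over the ring $\mathbb F_p[t]/(t^2)$, $p$ odd. The coefficient of $t$ in $(x+at)(y+bt)(z+ct)$ is $T=ayz+bzx+cxy$. Let
\[
Q=a+b+c+xy+yz+zx-x^2-y^2-z^2.
\]
Every monomial of $Q^2-2T$ omits one of the pairs $(x,a)$, $(y,b)$, $(z,c)$. Thus suitable unimodular $f,g,h$ turn the average of $e^{2\pi iT/p}fgh$ into a Gauss sum of modulus $(p^2)^{-1/4}$.

These functions have full rank as matrices. Over $\R$, we show that functions of high local rank give extra decay, by comparing rectangles of different shapes. Functions of low local rank lead to an incidence problem in the plane.

\subsection{Sharpness of Theorem \ref{thm:main}}\label{sec:sharp}

\begin{proposition}\label{prop:lower}
The norm of $\Lambda_d$ on $\prod_jL^{p_j}$ is $\gtrsim K(\lambda)$.
\end{proposition}
\begin{proof}
Take a $\lambda$-Knapp family. By \eqref{eq:ftc}, on each of its boxes $\lambda|S-\sum_jg_{j,R}\circ\pi_j|\le1$ for suitable $g_{j,R}$. Independently for each $R$, choose signs $\varepsilon_{j,R}$ uniformly subject to $\prod_j\varepsilon_{j,R}=1$. Put $f_j=\sum_R\varepsilon_{j,R}e^{-i\lambda g_{j,R}}\mathbf 1_{\pi_jR}$. Terms involving more than one box have mean zero, so the expectation of $\operatorname{Re}\Lambda_d$ is at least $n|R|\cos1$. Now divide by $\prod_j\|f_j\|_{p_j}=\prod_j(n|R|/\ell_j)^{u_j}$.
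\end{proof}

We record three families, with $c$ denoting a small constant.

First, let $\{\alpha:\nu\cdot\alpha=1\}$ support $\cn(S)$ at $\delta v$. The single box $\prod_j[0,c\lambda^{-\nu_j}]$ gives
\begin{equation}\label{eq:newtonlower}
K(\lambda)\gtrsim\lambda^{-1/\delta}.
\end{equation}

Second, let $A$ be a proper subset of $\{1,\dots,d\}$, possibly empty, and let $k=d-|A|$. Use sides $c$ for $j\in A$ and $c\lambda^{-1/k}$ for $j\notin A$, and place the boxes at lattice points of $\sum_{j\notin A}x_j=0$. Then $n\sim\lambda^{(k-1)/k}$, and
\begin{equation}\label{eq:universal}
K(\lambda)\gtrsim\lambda^{-(1-u(A))/k}.
\end{equation}
The case $k=1$ shows that decay requires $v_j>0$. Since $k=2^{k-1}$ for $k=1,2$, it also follows that $\delta_*\ge\gamma$ at the tuples \eqref{eq:old}, and whenever $d=3$ and $\vartheta\ge1$.

Third, for $S=(x_1+\dots+x_d)^m$ with $m\ge d$, cubes of side $c\lambda^{-1/m}$ along $\sum x_j=0$ give $\delta_*\ge m$. If $P<1$ then $\sum v_j>1$, so $\delta=m/\sum v_j<\delta_*$ for large $m$. Hence part (i) fails whenever $P<1$.

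\subsection{Growth estimates}
The next lemma is a standard consequence of Noetherianity; compare \cite{FY}.

\begin{lemma}\label{lem:growth}
Let $F$ be real analytic near the origin and let $U$ be small. Uniformly over boxes $R\subset U$ with sides $\ell$:
\begin{itemize}
\item[(a)] $\ell^\beta\|\partial^\beta F\|_R\lesssim_\beta\|F\|_R$, and $\|F\|_{3R}\lesssim\|F\|_R$ for the concentric triple $3R$;
\item[(b)] $|F|\gtrsim\|F\|_R$ outside a subset of $R$ of measure at most $|R|/(2d)$;
\item[(c)] on an axis-parallel segment in $U$, either $F\equiv0$ or $F$ has $O(1)$ zeros.
\end{itemize}
\end{lemma}
\begin{proof}
Expand $F(x+\ell t)=\sum_\beta b_\beta(x,\ell)t^\beta$, where $\ell t=(\ell_jt_j)_j$. For some $m$, the germs $b_\beta$ with $|\beta|\le m$ generate all the others. By Krull's intersection theorem, $F(x+\ell t)$ lies in the ideal they generate among convergent series in $(x,\ell,t)$. After dilating $\ell$ by a constant, this gives
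\[
|F(x+\ell t)|\lesssim\max_{|\beta|\le m}|b_\beta(x,\ell)|
\]
for small $x,\ell$ and complex $|t_j|\le10$. Divide by the maximum whenever it is nonzero. The resulting functions of $t$ form a normal family with no identically zero limit. Their suprema on $[0,1]^d$ are therefore bounded below, and Cauchy's estimates give (a). The zero set of each limit has measure zero, which gives (b). Allowing all but one of the $\ell_j$ to vanish, Hurwitz's theorem gives (c).
\end{proof}

\section{Local Estimates for \texorpdfstring{$d=3$}{d=3}}\label{sec:three}

Let $S$ be a model phase and let $\Lambda(f,g,h)$ be the integral in Theorem \ref{thm:three}. Multiplying $S$ by a bounded factor, we may assume that $\lambda=N^2$, where $N$ is a large power of $2$.

\subsection{Tiles and singular values}
For a rectangle $R=I\times J$, let $h_R:L^2(J)\to L^2(I)$ be the operator with kernel $h$, where both intervals carry probability measure. A \emph{tile} is a dyadic rectangle in $[0,1]^2$ of area $1/\lambda$. Thus square tiles have side $1/N$. Call $h$ \emph{normalized} if $\|h_R\|_{\HS}\le1$ for every tile.

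Let $\omega_h(\tau)$ be the largest value of $\|h_R\|$ among tiles with side $\tau$ in a specified variable. For normalized $h$,
\begin{equation}\label{eq:omega}
\omega_h(\tau)\le1,\qquad\omega_h(\tau)\le\max(\tau/\tau',\tau'/\tau)^{1/2}\,\omega_h(\tau').
\end{equation}
Indeed, shrinking one side of a rectangle by a factor $M$ multiplies the norm by at most $M^{1/2}$, while stacking rectangles does not increase the largest norm.

Fix a shape of tile, and on each tile of that shape keep some of the terms in the singular value decomposition of $h$. Call the result $h'$ a \emph{truncation}. It is obtained by orthogonally projecting the columns on each such tile, and also by projecting the rows. Hence on every tile $R$ whose side $I$ is at least as long as in the chosen shape, $h'_R=\Pi h_R$ for an orthogonal projection $\Pi$. On the remaining tiles, $h'_R=h_R\Pi$. In particular, truncation preserves normalization, and $\omega_{h'}\le\omega_h$.

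For dyadic $\sigma\le1$, a normalized function has \emph{level} $\sigma$ if all its nonzero singular values on square tiles lie in $(\sigma/2,\sigma]$.

Call a phase $\tilde S$ \emph{equivalent} to $S$ if $\lambda(S-\tilde S)$ is a smooth function, with bounded derivatives, of boundedly many bounded quantities that each depend on only one of $x,y,z$. By Fourier expansion, $e^{\pm i\lambda(S-\tilde S)}$ is then a sum of products of unimodular functions of one variable, with coefficients of total size $O(1)$. Such factors change neither singular values nor absolute values. We may therefore pass freely between equivalent phases in all the estimates below.

For dyadic $\ell\in[1/\lambda,1]$, average over dyadic intervals $I$ of length $\ell$ to define
\[
\ce^x_\ell(g,h)=\av_I\iint\big|\av_{x\in I}\,e^{i\lambda S}g(x,z)h(x,y)\big|^2dy\,dz.
\]
Define $\ce^y_\ell(f,h)$ and $\ce^z_\ell(f,g)$ in the same way.

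\begin{lemma}\label{lem:slab}
For normalized $g,h$, with $\omega$ referring to the variable $x$,
\begin{align*}
\ce^x_\ell(g,h)&\lessapprox(\lambda\ell)^{-1/2}\max_{1/\lambda\le\tau\le\ell}(\tau/\ell)^{1/2}\omega_g(\tau)\omega_h(\tau)\\
&\le(\lambda\ell)^{-1/2}\min(\omega_g(\ell),\omega_h(\ell)).
\end{align*}
\end{lemma}
\begin{proof}
Expanding the square gives $\ce^x_\ell\le\ell^{-1}\iint_{|x-x'|\le\ell}|B(x,x')|\,dx\,dx'$, where
\[
B(x,x')=\iint e^{i\mu\phi(y,z)}h(x,y)\overline{h(x',y)}\,g(x,z)\overline{g(x',z)}\,dy\,dz.
\]
Here $\mu=\lambda(x-x')$, and $\phi=(S(x,\cdot)-S(x',\cdot))/(x-x')$ is a model phase in two variables. Let $\tau\ge1/\lambda$ be the smallest dyadic number with $|x-x'|\le\tau$. Put $M=\lambda\tau$, so that $M\sim1+|\mu|$.

Insert an average over $y',z'$ in the dyadic $1/M$-intervals containing $y,z$. The factor $e^{i\mu(\phi(y,z)-\phi(y',z'))}$ is a uniformly smooth function of $y',z',M(y-y'),M(z-z')$. Expand it in a Fourier series and apply H\"ormander's inequality in $(y',z')$. This yields
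\[
|B(x,x')|\lesssim M^{-1/2}\sum_{n,n'\in\Z}(1+|n|+|n'|)^{-3}\,b_{h,n}(x,x')\,b_{g,n'}(x,x'),
\]
where
\[
b_{h,n}(x,x')^2=\av_{|J|=1/M}\big|\av_{y\in J}\,e^{inMy}h(x,y)\overline{h(x',y)}\big|^2.
\]
The points $x,x'$ lie in equal or adjacent dyadic $\tau$-intervals $I,I'$. The mean of $b_{h,n}^2$ over $I\times I'$ is $\av_J\|h_{I\times J}Vh_{I'\times J}^*\|_{\HS}^2$, with $V$ unitary, and so it is at most $\omega_h(\tau)^2$. There are $O(1/\tau)$ pairs $I,I'$. By Cauchy--Schwarz, the scale $\tau$ thus contributes $O(\ell^{-1}\tau(\lambda\tau)^{-1/2}\omega_g(\tau)\omega_h(\tau))$. Summing over $\tau$ proves the first inequality. The second follows from \eqref{eq:omega}.
\end{proof}

\subsection{Small singular values}

\begin{proposition}\label{prop:small}
If $h$ has level $\sigma\ge1/N$ and $f,g$ have levels at most $\sigma$, then $|\Lambda(f,g,h)|\lessapprox N^{-1/2}\sigma^{1/4}$.
\end{proposition}
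\begin{proof}
Partition the $(x,y)$-square into tiles $R=I\times J$ of any one shape, with corners $(x_I,y_J)$. The phase
\[
\tilde S=S(x,y_J,z)+S(x_I,y,z)-S(x_I,y_J,z)
\]
is equivalent to $S$. Indeed, $\lambda(S-\tilde S)=\lambda\int_{x_I}^x\int_{y_J}^y\partial_1\partial_2S$ is uniformly smooth in $x_I,y_J,z,(x-x_I)/|I|,(y-y_J)/|J|$. The resulting unimodular factors can all be absorbed into $f$ and $g$.

Put $\mathbf f=e^{i\lambda S(x_I,\cdot,z)}f(\cdot,z)\in L^2(J)$ and $\mathbf g=e^{-i\lambda S(\cdot,y_J,z)}\overline{g(\cdot,z)}\in L^2(I)$. With the phase $\tilde S$, every function $k(x,y)$ satisfies
\begin{gather*}
|\Lambda(f,g,k)|\le\av_{R,z}|\langle k_R\mathbf f,\mathbf g\rangle|,\\
\av_{R,z}\|k_R\mathbf f\|^2=\ce^y_{|J|}(f,k),\qquad\av_{R,z}\|k_R^*\mathbf g\|^2=\ce^x_{|I|}(g,k).
\end{gather*}
If the nonzero singular values of $T$ exceed $s/2$, then $T=TT^+T$ gives
\begin{equation}\label{eq:pinv}
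|\langle T\mathbf f,\mathbf g\rangle|\le2s^{-1}\|T\mathbf f\|\,\|T^*\mathbf g\|.
\end{equation}

Now truncate $h$ on the tiles with $|I|=\sigma/N$ and $|J|=1/(\sigma N)$. Write $h=h'+\sum_sh^s$, where $h'$ carries the singular values at most $\sigma$, and $h^s$ carries those in $(s/2,s]$, for dyadic $2\sigma\le s\le1$.

We estimate $h^s$ on these same tiles. Lemma \ref{lem:slab} gives $\ce^x_{\sigma/N}(g,h^s)\lessapprox(\sigma N)^{-1/2}s$. In the variable $y$, we claim that
\[
(\sigma N\tau)^{1/2}\omega_f(\tau)\omega_{h^s}(\tau)\le s\sigma^{1/2}\qquad\text{for }\tau\le1/(\sigma N).
\]
For $\tau\le1/N$ this follows from $(N\tau)^{1/2}\omega_f(\tau)\le\sigma\le s$. For larger $\tau$ it follows from $(\sigma N\tau)^{1/2}\omega_{h^s}(\tau)\le s$ and $\omega_f(\tau)\le\sigma^{1/2}$. All of these are instances of \eqref{eq:omega}. Thus $\ce^y_{1/(\sigma N)}(f,h^s)\lessapprox N^{-1/2}s\sigma$, and \eqref{eq:pinv} yields $|\Lambda(f,g,h^s)|^2\lessapprox N^{-1}\sigma^{1/2}$.

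We estimate $h'$ on square tiles, where $h'_R=\Pi h_R$. Applying \eqref{eq:pinv} to $\langle h_R\mathbf f,\Pi\mathbf g\rangle$ gives
\[
|\Lambda(f,g,h')|^2\lesssim\sigma^{-2}\,\ce^y_{1/N}(f,h)\,\ce^x_{1/N}(g,h').
\]
The first energy is $\lessapprox N^{-1/2}\sigma$. For the second, use \eqref{eq:omega} in the variable $x$. If $\tau\le\sigma/N$, then $(N\tau)^{1/2}\omega_{h'}(\tau)\le\sigma^{3/2}$. If $\sigma/N\le\tau\le1/N$, then $(N\tau)^{1/2}\omega_{h'}(\tau)\le\sigma$ and $\omega_g(\tau)\le\sigma^{1/2}$. So the second energy is $\lessapprox N^{-1/2}\sigma^{3/2}$, and again $|\Lambda(f,g,h')|^2\lessapprox N^{-1}\sigma^{1/2}$. There are $O(\log N)$ pieces in all.
\end{proof}

\subsection{An incidence estimate}
We quote the following special case of the two-ends Furstenberg inequality. It is due to Wang--Wu \cite[Theorem 2.1]{WW} for lines, which suffice when $S=xyz$, and to O'Regan--Wu--Yi \cite{OWY} for curves. In the usual terminology, the curves form a transversal Katz--Tao $(\rho,1)$-family with $(\epsilon,\epsilon^2)$-two-ends shadings.

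\begin{theorem}\label{thm:twoends}
Let $\rho\le1$ be dyadic, let $0<\epsilon<1$, and let $Y\subset[0,1]$ be $\rho$-separated. Let $\Gamma_y$, $y\in Y$, have norm $O(1)$ in $C^2([-2,2])$ and satisfy, everywhere,
\[
|\Gamma_y'-\Gamma_{y'}'|\sim|y-y'|,\qquad|\Gamma_y''-\Gamma_{y'}''|\lesssim|y-y'|.
\]
For each $y$, let $\mathcal P_y$ consist of $\sim k$ dyadic $\rho$-squares in $[0,1]^2$ meeting the graph of $\Gamma_y$. Suppose that every disc of radius $r\ge\rho$ meets $O(r^\epsilon k)$ squares of $\mathcal P_y$. Then
\[
\#\bigcup_y\mathcal P_y\gtrsim_\epsilon\rho^{O(\epsilon)}(k\rho)^{1/2}\,k\,\#Y.
\]
\end{theorem}

Let $X=\{0,1/N,\dots,1-1/N\}$ and let $\phi(y,z)$ be a model phase. In the next two lemmas, $B\ge1$ and $\cg\subset X^2$ is a set whose sections $\cg_y=\{z:(y,z)\in\cg\}$ satisfy
\begin{equation}\label{eq:KT}
\#(\cg_y\cap L)\le B(N|L|)^{1/2}\quad\text{for every dyadic interval $L$ with }|L|\ge1/N.
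\end{equation}

\begin{lemma}\label{lem:kakeya}
For every $W:X\times\Z\to[0,\infty)$,
\[
\sum_{y\in X}\sup_{\xi\in\R}\Big(\sum_{z\in\cg_y}W(z,\lfloor\xi-N\phi(y,z)\rfloor)\Big)^{5/2}\lessapprox BN\sum_{z,n}W(z,n)^{5/2}.
\]
\end{lemma}
\begin{proof}
Values of $W$ below $N^{-2}\sup W$ are negligible. By dyadic decomposition, we may take $W$ to be the indicator of a set $\mathcal P$. Identify $(z,n)$ with the $1/N$-square with corner $(z,n/N)$. Suppose that for each $y$ in a set $Y$, some curve $z\mapsto\xi_y/N-\phi(y,z)$ passes through $\mathcal P$ above a set $Z_y\subset\cg_y$ of $k$ points. It suffices to show that $k^{5/2}\#Y\lessapprox BN\,\#\mathcal P$.

Choose a dyadic interval $L_y$, of length at least $1/N$, maximizing $|L|^{-\epsilon}\#(Z_y\cap L)$. At a logarithmic cost we may assume that $|L_y|=\theta$ and $\#(Z_y\cap L_y)\sim k'$ for all $y$. Then
\[
N^{-\epsilon}k\lesssim k'\lesssim B(N\theta)^{1/2}.
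\]
Put $\rho=1/(N\theta)$ and keep a $\rho$-separated subset of $Y$ of size at least $\theta\,\#Y$. Above $L_y$, each curve meets $O(1)$ dyadic $\theta$-squares. Assign it to one that contains $\sim k'$ of its chosen squares.

Dilate each $\theta$-square to the unit square. The conditions on the curves in Theorem \ref{thm:twoends} follow from $|\phi_{yz}|\sim1$. The condition on discs follows from the maximality of $L_y$. Summing the conclusion over the $\theta$-squares gives
\[
\#\mathcal P\gtrsim N^{-O(\epsilon)}k'^{3/2}(N\theta)^{-1/2}\theta\,\#Y\gtrsim N^{-O(\epsilon)}\frac{k^{5/2}\,\#Y}{BN}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:incidence}
Let $\mathcal H=L^2([0,1])$. For $y,z\in X$, let $h_y$ and $g_z$ be measurable maps from $[0,1]$ to the unit ball of $\mathcal H$. Suppose that
\[
\Big\|\int_0^1e^{iN\phi(y,z)t}\,h_y(t)\otimes g_z(t)\,dt\Big\|_{\mathcal H\otimes\mathcal H}\ge\alpha\qquad\text{for all }(y,z)\in\cg.
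\]
Then $\alpha^{22}(\#\cg)^{13}\lessapprox B^{19/2}N^{77/4}$.
\end{lemma}
\begin{proof}
For a Hilbert space valued function $F$ on $[0,1]$, write $\widehat F(\xi)=\int_0^1e^{-i\xi t}F(t)\,dt$. The Sobolev inequality and Plancherel's theorem give
\begin{equation}\label{eq:sampling}
\sum_{n\in\Z}\sup_{[n,n+1]}\|\widehat F\|^2\lesssim\|F\|_2^2.
\end{equation}

By duality, there are operators $\Theta_{yz}$ on $\mathcal H$ with $\|\Theta_{yz}\|_{\HS}\le1$ and
\[
\int_0^1e^{iN\phi(y,z)t}\langle\Theta_{yz}g_z(t),\overline{h_y(t)}\rangle\,dt\ge\alpha\qquad\text{on }\cg.
\]
Define
\[
T_y(t)=\sum_{z\in\cg_y}e^{iN\phi(y,z)t}\Theta_{yz}g_z(t),\qquad Q=\sum_y\|T_y\|_2^2,\qquad D=BN^{1/2}.
\]
Then $\|T_y(t)\|\le D$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:Qlower}
\alpha^2(\#\cg)^2\le NQ.
\end{equation}

Let $\cg^z=\{y:(y,z)\in\cg\}$. Put $F_{yy'}=T_y\otimes\overline{T_{y'}}$, and
\[
b(y,y',z)=\big\|\widehat{F_{yy'}}\big(N\phi(y,z)-N\phi(y',z)\big)\big\|,\qquad\Sigma=\sum_z\sum_{y,y'\in\cg^z}b(y,y',z)^{13/4}.
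\]
Expand one copy of $T_y$ in $Q$. Since $\|g_z\|_2\le1$ and $\|\Theta_{y'z}\Theta_{yz}^*\|_{\HS}\le1$,
\begin{align}
Q&\le\sum_z\Big\|\sum_{y\in\cg^z}e^{-iN\phi(y,z)t}\Theta_{yz}^*T_y(t)\Big\|_{L^2_t}\notag\\
&\le\sum_z\Big(\sum_{y,y'\in\cg^z}b(y,y',z)\Big)^{1/2}\le(\#\cg)^{9/13}(N\Sigma)^{2/13}.\label{eq:Qupper}
\end{align}
The last step is H\"older's inequality, first in $(y,y')$ and then in $z$.

To bound $\Sigma$, fix $y'$ and let $M_y=\sup_\xi\|\widehat{F_{yy'}}(\xi)\|$. Let $W(z,n)$ be the supremum on $[n,n+1]$ of the norm of the Fourier transform of $g_z\otimes\overline{T_{y'}}$. By the definition of $T_y$,
\[
M_y\le\sup_\xi\sum_{z\in\cg_y}W(z,\lfloor\xi-N\phi(y,z)\rfloor).
\]
By \eqref{eq:sampling}, $\sum_nW(z,n)^2\lesssim D^2$, so $\sum_{z,n}W(z,n)^{5/2}\lesssim ND^{5/2}$. Lemma \ref{lem:kakeya} now gives
\[
\sum_yM_y^{5/2}\lessapprox BN^2D^{5/2}.
\]

Next, the function $z\mapsto N\phi(y,z)-N\phi(y',z)$ has derivative of size $N|y-y'|$. By \eqref{eq:KT}, it maps $O(m_y)$ points of $\cg_y$ into any unit interval, where $m_y=B(|y-y'|+1/N)^{-1/2}$. Hence \eqref{eq:sampling} gives
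\[
\sum_{z\in\cg_y}b(y,y',z)^{13/4}\lesssim M_y^{5/4}\,m_y\,D^2\|T_{y'}\|_2^2.
\]
We have $\sum_ym_y^2\lessapprox B^2N$. Summing in $y$ by Cauchy--Schwarz, and then in $y'$, we obtain
\[
\Sigma\lessapprox B^{3/2}N^{3/2}D^{13/4}Q.
\]
With \eqref{eq:Qupper}, this yields $Q^{11}\lessapprox(\#\cg)^9B^3N^5D^{13/2}$. Substituting \eqref{eq:Qlower} completes the proof.
\end{proof}

\subsection{Large singular values}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $|f|,|g|,|h|\le1$ and put $E=N^{1/776}$. It suffices to prove
\begin{equation}\label{eq:goal}
|\Lambda(f,g,h)|\lessapprox N^{-1/2}E^{-1}=\lambda^{-\frac14-\frac1{1552}}.
\end{equation}

Write points of the cube as $q+s/N$, with $q\in X^3$ and $s\in[0,1)^3$. By Taylor's theorem, the phase $S(q)+\nabla S(q)\cdot s/N$ is equivalent to $S$, and we work with it. In the coordinates $s$, let $H,F,G$ be the operators with kernels
\[
e^{iN\partial_1S(q)s_1}h(s_1,s_2),\qquad e^{iN\partial_2S(q)s_2}f(s_2,s_3),\qquad e^{iN\partial_3S(q)s_3}g(s_1,s_3),
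\]
which integrate in $s_2,s_3,s_1$ respectively. Then
\[
\Lambda=\av_q\,e^{i\lambda S(q)}\Lambda_q,\qquad\Lambda_q=\tr(GHF).
\]

Decompose each function by the dyadic size of its singular values on square tiles. The part with singular values at most $1/N$ contributes $O(1/N)$, since $|\tr(GHF)|\le\|G\|_{\HS}\|H\|\|F\|_{\HS}$, and similarly for the other factors. There remain $O(\log^3N)$ triples. After permuting the variables, we may assume that $f,g,h$ have levels
\[
1/N\le\sigma_1\le\sigma_2\le\sigma_3.
\]
They are truncations of functions bounded by $1$, so their rows and columns on square tiles have mean square at most $1$. By Proposition \ref{prop:small}, we may also assume that $\sigma_3\ge E^{-4}$.

Put $a_1=\|GH\|_{\HS}$, $a_2=\|HF\|_{\HS}$ and $a_3=\|FG\|_{\HS}$. Their mean squares are the three energies at scale $1/N$. By Lemma \ref{lem:slab},
\begin{equation}\label{eq:means}
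\av_qa_1^2\lessapprox N^{-1/2}\sigma_2,\qquad\av_qa_2^2+\av_qa_3^2\lessapprox N^{-1/2}\sigma_1.
\end{equation}
We also have $\Lambda_q=\tr((GH)H^+(HF))=\tr((GH)H^+(HF)F^+(FG)G^+)$, so
\begin{equation}\label{eq:trace}
|\Lambda_q|\lesssim\frac{a_1a_2}{\sigma_3},\qquad|\Lambda_q|\lesssim\frac{a_1a_2a_3}{\sigma_1\sigma_2\sigma_3}.
\end{equation}
We divide the cubes into three classes.

\textbf{Case 1: cubes in heavy intervals.} For $(x,y)\in X^2$, call a dyadic interval $L$ of length at least $1/N$ \emph{heavy} if
\[
\sum_{z\in X\cap L}a_1(x,y,z)^2>E^2\sigma_2(N|L|)^{1/2}.
\]
Let $\Omega_\theta$ be the union of the boxes $[x,x+\frac1N)\times[y,y+\frac1N)\times L$, where $L$ is a maximal heavy interval of length $\theta$. These $O(\log N)$ sets are disjoint. By \eqref{eq:means},
\[
|\Omega_\theta|\le\frac{\theta}{N^2}\cdot\frac{N^3\,\av_qa_1^2}{E^2\sigma_2(N\theta)^{1/2}}\lessapprox E^{-2}\theta^{1/2}.
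\]
Integrate first in $z$, and recall that $h$ is normalized. By Cauchy--Schwarz and Lemma \ref{lem:slab}, the integral over $\Omega_\theta$ is at most
\[
|\Omega_\theta|^{1/2}\,\ce^z_\theta(f,g)^{1/2}\lessapprox E^{-1}\theta^{1/4}(\lambda\theta)^{-1/4}=N^{-1/2}E^{-1}.
\]

\textbf{Case 2: remaining cubes with $a_1\le\sigma_2\sigma_3/E$.} By \eqref{eq:trace} and \eqref{eq:means}, these contribute
\[
\lesssim(E\sigma_1)^{-1}\av_qa_2a_3\lessapprox N^{-1/2}E^{-1}.
\]

\textbf{Case 3: all other cubes.} Since $a_1\le1$, these fall into $O(\log N)$ groups on which $\alpha<a_1\le2\alpha$, with $\alpha\ge\sigma_2\sigma_3/E$. Fix a group and a value of $x$, and let $\cg$ be the corresponding set of pairs $(y,z)$. No interval meeting $\cg_y$ is heavy. Hence \eqref{eq:KT} holds with $B=E^2\sigma_2/\alpha^2$, and $B\ge1$ unless $\cg$ is empty.

Apply Lemma \ref{lem:incidence} with $\phi=\partial_1S(x,\cdot,\cdot)$ and
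\[
h_y(t)=h(x+t/N,\,y+\cdot/N),\qquad g_z(t)=g(x+t/N,\,z+\cdot/N).
\]
The norm in its hypothesis is exactly $a_1(x,y,z)$. We obtain
\[
\big(\alpha^2N^{-3/2}\#\cg\big)^{13}\lessapprox\alpha^4B^{19/2}N^{-1/4}\le E^{34}\sigma_2^{-11/2}\sigma_3^{-15}N^{-1/4}.
\]
Let $\Lambda'$ be the contribution of the group. Use the first bound in \eqref{eq:trace}, Cauchy--Schwarz, and \eqref{eq:means} for $a_2$. This gives
\begin{align*}
(N|\Lambda'|^2)^{13}&\lessapprox\sigma_1^{13}\sigma_3^{-26}\cdot E^{34}\sigma_2^{-11/2}\sigma_3^{-15}N^{-1/4}\\
&\le E^{34}\sigma_3^{-67/2}N^{-1/4}\le E^{168}N^{-1/4}=E^{-26}.
\end{align*}
Thus $|\Lambda'|\lessapprox N^{-1/2}E^{-1}$, which proves \eqref{eq:goal}.
\end{proof}

\section{Local Estimates in Higher Dimensions}\label{sec:higher}

\begin{theorem}\label{thm:local}
Let $S$ be a model phase, let $d\ge3$, and suppose that every $v_j>0$. For $\lambda\ge0$ and $\gamma$ as in \eqref{eq:gamma},
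\[
\Big|\int_{[0,1]^d}e^{i\lambda S}\prod_jf_j\circ\pi_j\Big|\lesssim(1+\lambda)^{-1/\gamma}\prod_j\|f_j\|_{p_j}.
\]
\end{theorem}
\begin{proof}
Call $(u;s)$ \emph{admissible} if the estimate holds for all model phases with exponent $s$ in place of $1/\gamma$. Admissibility is preserved by permuting or decreasing the $u_j$. By multilinear interpolation, it is also preserved by convex combinations.

\textbf{Step 1: raising the dimension.} We use the $TT^*$ induction of \cite{GOX}. Suppose that $(u';s)$ is admissible in the variables $x_2,\dots,x_d$, with $s<1$ and $P'=\sum u_j'<2-s$. Apply Cauchy--Schwarz to remove $f_1$. The difference quotients of $S$ in $x_1$ are model phases, so the square of the integral is
\[
\lesssim(1+\lambda)^{-s}\|f_1\|_2^2\iint|t-t'|^{-s}\Psi(t)\Psi(t')\,dt\,dt',\qquad\Psi(t)=\prod_{j\ge2}\|f_j(t,\cdot)\|_{2/u_j'}.
\]
H\"older's inequality gives $\|\Psi\|_{2/P'}\le\prod_{j\ge2}\|f_j\|_{2/u_j'}$. By Young's inequality on $[0,1]$, the double integral is $\lesssim\|\Psi\|_{2/P'}^2$. Hence $((\frac12,\frac12u');\frac s2)$ is admissible.

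Starting from Theorem \ref{thm:three}, it follows that $(0;\frac{401}{400}2^{1-d})$ is admissible for every $d\ge3$.

\textbf{Step 2: extreme exponents.} Fix $t\in[0,1]$. Let $F(0)=0$ and $F(j)=1-t2^{-j}$ for $j\ge1$. For $0\le k\le d-2$, let $u^{(k)}$ have entries $F(j)-F(j-1)$ for $j\le k$, and all its other entries equal to
\[
b_k=\frac{F(d-1)-F(k)}{d-1-k}.
\]
Since $F$ is concave, the entries of $u^{(k)}$ are nonincreasing, and so is the sequence $b_k$.

We claim that $(u^{(k)};t2^{1-d})$ is admissible. This pair is affine in $t$, so it is enough to check $t=0$ and $t=1$. For $t=0$, the case $k=0$ is the Loomis--Whitney inequality, and otherwise $u^{(k)}=(1,0,\dots,0)$. For $t=1$, start from \eqref{eq:diag} in dimension $d-k$ and apply Step 1 $k$ times. At each stage $P'\le\frac32-s$, so Step 1 applies.

\textbf{Step 3: interpolation.} Suppose that $\vartheta\ge1$ and take $t=2^{d-1}/\gamma$. Arrange that $u_1\ge\dots\ge u_d$. By \eqref{eq:gamma}, $u_1+\dots+u_j\le F(j)$ for $j\le d-1$. Consequently $u_d\le b_0$, and
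\[
u_1+\dots+u_j\le F(d-1)-(d-1-j)u_d\qquad(1\le j\le d).
\]
If $u_d\le b_{d-2}$, let $u^*=u^{(d-2)}$. Otherwise $b_{k+1}\le u_d\le b_k$ for some $k$, and we let $u^*$ be the convex combination of $u^{(k)}$ and $u^{(k+1)}$ with last entry $u_d$. Its partial sums are $F(j)$ for $j\le k$, and $F(d-1)-(d-1-j)u_d$ for $j>k$.

In both cases the partial sums of $u^*$ dominate those of $u$. By the characterization of weak majorization \cite{MO}, $u$ is bounded entrywise by a convex combination of permutations of $u^*$. Hence $(u;1/\gamma)$ is admissible.

If $0<\vartheta<1$, interpolate between $(u/\vartheta;2^{1-d})$ and $(0;\frac{401}{400}2^{1-d})$, with weights $\vartheta$ and $1-\vartheta$. The case $\vartheta=0$ was settled in Step 1.
\end{proof}

\section{Decomposition into Boxes and Proof of Main Theorem}\label{sec:proof}

Write $\Phi=D_dS$. Take $U$ so small that its sides and $|U|\,\|\Phi\|_U$ are at most $1$, and that Lemma \ref{lem:growth} applies to $\Phi$ and to each $\partial_j\Phi$. Call a box $R$ with sides $\ell$
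\begin{itemize}
\item \emph{flat} if $\lambda|R|\,\|\Phi\|_R\le1$;
\item \emph{regular} if $\ell_j\|\partial_j\Phi\|_R\le\|\Phi\|_R/(2d)$ for every $j$.
\end{itemize}
On a regular box, $|\Phi|\ge\|\Phi\|_R/2$.

Whenever $|\Phi|\sim\|\Phi\|_R$ on $R$, rescaling $R$ to the unit cube produces a model phase with parameter $\lambda|R|\,\|\Phi\|_R$, by Lemma \ref{lem:growth}(a). Theorem \ref{thm:local} then gives
\begin{equation}\label{eq:box}
\Big|\int_Re^{i\lambda S}\prod_jf_j\circ\pi_j\Big|\lesssim\ell^v\big(1+\lambda|R|\,\|\Phi\|_R\big)^{-1/\gamma}\prod_j\|f_j\|_{L^{p_j}(\pi_jR)}.
\end{equation}
The same bound holds on flat boxes, by the case $\lambda=0$ of that theorem applied to the $|f_j|$.

\begin{lemma}\label{lem:partition}
Up to a null set, $U$ can be partitioned into boxes that are flat or regular. These boxes fall into $O(\log^{2d+1}\lambda)$ classes. Within a class the boxes have the same sides, and their images under each $\pi_j$ are pairwise disjoint.
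\end{lemma}
\begin{proof}
Start from $U$. Whenever a box is neither flat nor regular, bisect it in a direction $j$ for which regularity fails. A bisected box has $|R|\gtrsim1/\lambda$ and $\|\Phi\|_R\ge1/\lambda$. So the process stops, and only $O(\log^d\lambda)$ shapes occur.

If $R$ is bisected in direction $j$, Lemma \ref{lem:growth}(b) for $\partial_j\Phi$ gives
\[
\frac1{|\pi_jR|}\int_R\frac{|\partial_j\Phi|}{|\Phi|+\lambda^{-1}}\gtrsim\frac{\ell_j\|\partial_j\Phi\|_R}{\|\Phi\|_R}\gtrsim1.
\]
By Lemma \ref{lem:growth}(c), $\Phi$ has $O(1)$ intervals of monotonicity on each segment in direction $j$. The integrand therefore has integral $O(\log\lambda)$ along each such segment. Thus, among the boxes with a given shape and a given projection $\pi_jR$, only $O(\log\lambda)$ are bisected in direction $j$.

It follows that a line in direction $j$ meets $O(\log^{d+1}\lambda)$ boxes that are bisected in direction $j$. Bisections in other directions do not change the number of boxes on the line. So it meets $O(\log^{d+1}\lambda)$ final boxes.

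Final boxes of one shape have equal or disjoint projections. Each shares a projection with $O(\log^{d+1}\lambda)$ others of that shape. Greedy coloring within each shape now gives the classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Subdivide each class according to the dyadic number $t\in[1,\lambda]$ for which
\[
t\le\min\big(\lambda,(|R|\,\|\Phi\|_R)^{-1}\big)<2t.
\]
Each subclass is a $t$-Knapp family. If it has $n$ boxes, then H\"older's inequality and the disjointness of the projections give
\[
\sum_R\prod_j\|f_j\|_{L^{p_j}(\pi_jR)}\le n^{\max(1-P,0)}\prod_j\|f_j\|_{p_j}.
\]
Since a single box is also a Knapp family, $n^{\max(1-P,0)}\ell^v\le K(t)$. Summing \eqref{eq:box}, we find
\begin{equation}\label{eq:upper}
|\Lambda_d(f_1,\dots,f_d)|\lesssim\log^{2d+2}\lambda\,\sup_{1\le t\le\lambda}(t/\lambda)^{1/\gamma}K(t)\,\prod_j\|f_j\|_{p_j}.
\end{equation}
This proves the main estimate, and Proposition \ref{prop:lower} gives the assertion on sharpness.

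\textbf{Part (i).} If $P\ge1$, only single boxes matter in $K(\lambda)$. For each vertex $\alpha$ of $\cn(S)$, we have $|\partial^\alpha S|\gtrsim1$ on $U$ if $U$ is small. Lemma \ref{lem:growth}(a) then gives $\ell^\alpha\lesssim|R|\,\|\Phi\|_R$. By convexity this extends to all $\alpha\in\cn(S)$, including $\delta v$. So flat boxes satisfy $\ell^v\lesssim\lambda^{-1/\delta}$. Together with \eqref{eq:newtonlower}, this shows that $K(\lambda)\sim\lambda^{-1/\delta}$. Now apply \eqref{eq:upper}.

\textbf{Part (ii).} Here $K(\lambda)$ is the supremum of the total volumes of Knapp families, and $1/\delta_*\le1/d$ by \eqref{eq:universal}. On a regular box that is not flat, $w\gtrsim|R|\,\|\Phi\|_R>1/\lambda$. Hence, for a small constant $c$, the set $\{w\le c/\lambda\}$ is covered by the flat boxes of Lemma \ref{lem:partition}. Its measure is therefore $\lessapprox K(\lambda)$. This shows that $w^{-s}$ is integrable for $0<s<1/\delta_*$.

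Conversely, suppose that $0<s\le1/d$ and $w^{-s}\in L^1(U)$. We show that every $\lambda$-Knapp family has volume $\lessapprox\lambda^{-s}$. Its volume is at most $\min_j\ell_j$, so we may assume that every $\ell_j\ge1/\lambda$. Shrinking by a bounded factor, we may also assume that its boxes are dyadic subboxes of $U$.

Enlarge each box $R$ as follows. If the current box $R'$ satisfies $\ell_j'\|\partial_j\Phi\|_{R'}\le\|\Phi\|_{R'}/\log\lambda$ for some $j$, and its $j$th side is shorter than that of $U$, replace that side by its dyadic parent. By Lemma \ref{lem:growth}(a) for $\partial_j\Phi$, one step multiplies $\|\Phi\|_{R'}$ by at most $1+O(1/\log\lambda)$. The process ends after $O(\log\lambda)$ steps, at a box $R^*$ with $\|\Phi\|_{R^*}\lesssim\|\Phi\|_R$.

For each $j$, either $\ell_j^*\sim1$ or $\ell_j^*\|\partial_j\Phi\|_{R^*}>\|\Phi\|_{R^*}/\log\lambda$. By Lemma \ref{lem:growth}(b), on at least half of $R^*$ we have
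\[
w\lessapprox|R^*|\,\|\Phi\|_R\le\frac{|R^*|}{\lambda|R|}.
\]
Because their projections are disjoint, the members of the family inside $R^*$ fill at most the fraction $\min_j\ell_j/\ell_j^*\le(|R|/|R^*|)^s$ of it. Their volume is therefore $\lessapprox\lambda^{-s}\int_{R^*}w^{-s}$. Distinct boxes $R^*$ of one shape are disjoint, and there are $O(\log^d\lambda)$ shapes. Summing gives $K(\lambda)\lessapprox\lambda^{-s}$.

\textbf{Part (iii).} We use the dyadic decomposition of \cite{GOX}. Partition each orthant into boxes $R$ on which $\ell_j\le|x_j|<2\ell_j$. For nondegenerate $S$, \cite[Corollary 2.3 and Lemma 2.4]{GOX} give $|R|\,|\Phi|\sim\max_{\alpha\in\cn(S)}\ell^\alpha$ on $R$. Hence \eqref{eq:box} applies, and the norm of $\Lambda_d$ is
\[
\lesssim\sum_\ell\ell^v(1+\lambda\ell^{\delta v})^{-1/\gamma}.
\]
If $\delta<\gamma$, this is at most $\lambda^{-1/\gamma}\sum_\ell\ell^{(1-\delta/\gamma)v}\lesssim\lambda^{-1/\gamma}$. If $\delta\ge\gamma$, each term is at most $\min(\ell^v,\lambda^{-1/\delta})$, and the sum is $O(\lambda^{-1/\delta}\log^d\lambda)$.
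\end{proof}

\end{document}
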